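\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage}
\usepackage[colorlinks]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Aa}{\mathbf{A}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Fq}{\mathbf{F}_q}
\newcommand{\bFq}{\overline{\mathbf{F}}_q}
\newcommand{\mcA}{\mathscr{A}}
\newcommand{\mcC}{\mathscr{C}}
\newcommand{\mcD}{\mathscr{D}}
\newcommand{\mcF}{\mathscr{F}}
\newcommand{\mcH}{\mathscr{H}}
\newcommand{\mcL}{\mathscr{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bP}{\boldsymbol{P}}
\newcommand{\bK}{\mathbf{K}}
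\newcommand{\eps}{\varepsilon}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Bilinear forms with trace functions]{Bilinear forms with trace
functions:\\ a larger saving and arbitrary monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be an irreducible trace function modulo a prime $q$ which is not
of the type $\chi(x)e(ax/q)$. We show that bilinear forms with kernel
$K(mn)$ and variables of size $q^{1/2}$ are smaller than the trivial
bound by a factor $q^{-1/32+\eps}$. The previous exponents were $1/96$
for sheaves with non-solvable monodromy and $1/64$ for hyper-Kloosterman
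sums. We also remove the monodromy hypothesis from the theorem of
Fouvry, Kowalski, Michel and Sawin in the range $MN\geq q^{3/4+\delta}$.
For the kernel $K(m\ov n)$, we lower the length needed for a power
saving from $q^{3/8+\delta}$ to $q^{1/4+\delta}$.

The main idea is to cover the points of small height of a projective
space by lines, and to apply the Riemann Hypothesis along these lines.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Short bilinear sums of trace functions}

Many questions about primes and about moments of $L$-functions come down
to finding cancellation in a bilinear form
\[
 B(\alpha,\beta)=\sum_{m\sim M}\sum_{n\sim N}\alpha_m\beta_nK(mn),
\]
where only the size of the coefficients is known. Throughout this paper,
$q$ is a prime and $K$ is the trace function of a middle-extension
$\ell$-adic sheaf $\mcF$ on $\Aa^1_{\Fq}$ which is \emph{pure of weight
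$0$ and geometrically irreducible}. We write $c(\mcF)$ for its
complexity. The trivial bound for $B(\alpha,\beta)$ is
$\|\alpha\|_2\|\beta\|_2(MN)^{1/2}$, and the completion method improves
on it only when one variable is longer than $q^{1/2}$
(see \cite[Th.~1.17]{FKM2}).

Shorter sums were treated by Friedlander and Iwaniec \cite{FI} and by
Fouvry and Michel \cite{FM} for special kernels of rank one, and by
Kowalski, Michel and Sawin \cite{KMS,Pisa} for hyper-Kloosterman sums.
Fouvry, Kowalski, Michel and Sawin \cite[Th.~1.1]{FKMS} then obtained a
power saving for $MN\geq q^{3/4+\delta}$ whenever the geometric
monodromy group of $\mcF$ is not solvable. They left the solvable case
open \cite[\S1.4]{FKMS}.

In applications, the critical case is often $M=N=q^{1/2}$. There the
method of \cite{FKMS} saves $q^{-1/96}$ (take $l=6$ in its Theorem~1.3,
with the refinement which is available when $3\mid l$), and \cite{KMS}
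saves $q^{-1/64}$ for hyper-Kloosterman sums. For classical Kloosterman
sums, Blomer and Pascadi \cite{BP} recently reached $q^{-1/32}$, through
a link with quadratic characters which is particular to that kernel.

We say that $\mcF$ is \emph{Kummer} if it is geometrically isomorphic on
$\Gm$ to a Kummer sheaf $\mcL_\chi$, possibly trivial. As in
\cite{FKM2}, we call it \emph{exceptional} if the same holds with
$\mcL_\chi\otimes\mcL_{\psi(ax)}$ for some $a$. In that case $K(x)$ is
proportional to $\chi(x)e(ax/q)$. Here is a simple form of our main
result.

\begin{theorem}\label{th-main}
Assume that $\mcF$ is not exceptional.
\begin{enumerate}
\item For each $\delta>0$ there is $\eta>0$, depending only on $\delta$,
such that
\[
 B(\alpha,\beta)\ll\|\alpha\|_2\|\beta\|_2(MN)^{1/2-\eta}
\]
whenever $q^\delta\leq M,N\leq q/2$ and $MN\geq q^{3/4+\delta}$.
\item If $1\leq M,N\leq q^{1/2}$, then for any $\eps>0$ we have
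\[
 B(\alpha,\beta)\ll\|\alpha\|_2\|\beta\|_2\,q^{1/2-1/32+\eps}.
\]
\end{enumerate}
The implied constants depend only on $c(\mcF)$ and on $\delta$ or $\eps$.
\end{theorem}

\begin{remark}
Part (1) is \cite[Th.~1.1]{FKMS} with no condition on the monodromy
group. The remaining hypothesis cannot be dropped. If
$K(x)=\chi(x)e(ax/q)$ with $a\in\{0,1\}$, and if $\alpha=\beta=\ov\chi$,
there is no cancellation for $MN\leq q/100$. Every exceptional sheaf is
a multiplicative translate of one of these.
\end{remark}

The proofs rest on three ingredients.
\begin{itemize}
\item After Cauchy--Schwarz and Poisson summation, we have to sum a
trace function over the points of small height of $\Pp^2$. We cover
these points exactly by lines of small height, using a dual form of the
$\delta$-symbol of Duke, Friedlander and Iwaniec \cite{DFI}.
\item We show that a given irreducible sheaf occurs along only boundedly
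many of these lines (Proposition~\ref{pr-rigid}). The proof uses the
convolution formalism of Gabber--Loeser \cite{GL} and Katz \cite{CE},
and no monodromy group is computed.
\item For part (1), we apply the $+uv$ shift of Vinogradov and Karatsuba
to both variables at once. The resulting complete sums are handled by
Xu's method \cite{Xu}, in the form developed in \cite{FKMS}.
\end{itemize}

\subsection{General statements}

Part (2) of Theorem~\ref{th-main} is a special case of the following
estimate.

\begin{theorem}\label{th-saving}
Assume that $\mcF$ is not exceptional. Let $1\leq M\leq N\leq q/2$ with
$MN\leq q$. For any $\eps>0$, we have
\[
 B(\alpha,\beta)\ll q^\eps\|\alpha\|_2\|\beta\|_2(MN)^{1/2}
 \Bigl(\frac1{M^{1/2}}+\Bigl(\frac{q^4}{M^2N^7}\Bigr)^{1/16}
 +\Bigl(\frac{q^3}{M^2N^5}\Bigr)^{1/16}\Bigr),
\]
where the implied constant depends only on $\eps$ and $c(\mcF)$.
\end{theorem}

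\begin{remark}
For $N=q^{1/2}$ and $M=q^{1/4+\delta}$ with $0<\delta\leq1/4$, the
exponent of the saving is $\delta/8$, while that of \cite{Pisa,FKMS} is
at most $\delta^2/6$. For $M=N$, the bound is non-trivial beyond
$q^{4/9}$, against $q^{11/24}$ in \cite{KMS} and $q^{13/28}$ in
\cite{BP}.
\end{remark}

The results of \cite{FKMS} also apply to monomial kernels $K(m^bn^c)$,
always under the condition $MN\geq q^{3/4+\delta}$. For quotients, a
covering argument gives a larger range.

\begin{theorem}\label{th-quotient}
Assume that $\mcF$ is not Kummer. For each $\delta>0$ there is $\eta>0$,
depending only on $\delta$, such that
\[
 \sum_{m\sim M}\sum_{n\sim N}\alpha_m\beta_nK(m\ov n)
 \ll\|\alpha\|_2\|\beta\|_2(MN)^{1/2-\eta}
\]
whenever $q^{1/4+\delta}\leq M,N\leq q/2$. The implied constant depends
only on $\delta$ and $c(\mcF)$.
\end{theorem}

For $M=N$, this replaces $MN\geq q^{3/4+\delta}$ by
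$MN\geq q^{1/2+\delta}$. Taking $K(x)=\chi(1+x)$, the theorem bounds
$\sum_{m,n}\chi(m+n)$, and one recognizes in $1/4$ the exponent of
Burgess \cite{Burgess}.

\subsection{What remains open}

One would most like a power saving for the kernel $K(mn)$ when
$MN\geq q^{1/2+\delta}$. We do not prove this, and for that kernel we do
not lower the exponent $3/4$.

The following heuristic suggests that more than square-root cancellation
in complete sums is needed. Replace $K(mn)$ by a product
$\alpha_m\beta_n$ of random signs when $m$ and $n$ are primes. The signs
disappear only from products such as
$K(m_1n_1)\ov{K(m_1n_2)K(m_2n_1)}K(m_2n_2)$, which are functions on a
threefold. When $MN<q^{3/4}$, the roughly $(MN)^2$ modified points are
hidden by an error term $q^{3/2}$. For $K(m\ov n)$ the threefold is
$\Pp^3$, and it contains many lines on which these points are visible.

We also use throughout that both variables lie in dyadic intervals,
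whereas \cite[Th.~1.3]{FKMS} allows one of them to run over any set.

\subsection{Outline of the paper}
\begin{itemize}
\item Section~\ref{sec-prelim} collects the results that we quote.
\item Section~\ref{sec-lines} studies correlation sums along lines.
\item Section~\ref{sec-cover} contains the proof of
Theorem~\ref{th-saving}.
\item Sections~\ref{sec-mono} and~\ref{sec-quot} prove
Theorem~\ref{th-main}(1) and Theorem~\ref{th-quotient}. Each depends
only on Section~\ref{sec-prelim}.
\end{itemize}

\subsection*{Notation}
We write $n\sim N$ for $N\leq n<2N$, and we put $e(x)=e^{2i\pi x}$,
$\psi(x)=e(x/q)$ and $\widehat f(y)=\int_{\Rr}f(x)e(-xy)dx$. The operator
norm of a matrix $A$ is $\|A\|$. A quantity is \emph{bounded} if it is
bounded in terms of $c(\mcF)$, $\delta$ and $\eps$, and implied constants
may depend on these. We may and do assume that $q$ is large in the same
sense. We write $X\lessapprox Y$ for $X\ll q^{O(\eps)}Y$.

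\section{Algebro-geometric preliminaries}\label{sec-prelim}

We follow the conventions of \cite[\S2]{FKMS}. The letter $k$ denotes a
finite extension of $\Fq$, and $Q=|k|$. Trace functions over $k$, and the
character $\psi\circ\Tr_{k/\Fq}$, keep their names. The value $K(0)$
plays no role, so we replace $\mcF$ and its dual $\mcF^\vee$ by the
extensions by zero of their restrictions to $\Gm$. Their trace functions
are $K$ and $\ov K$, with $K(0)=0$.

We use two facts from Quantitative Sheaf Theory. Tensor products,
pullbacks and direct images with compact support, along maps of bounded
degree, preserve bounded complexity \cite[Th.~6.8]{QST}. A complex of
bounded complexity has lisse cohomology sheaves along a smooth
stratification of bounded degree \cite[Lemma~6.26]{QST}. The degree of a
variety is the sum of the degrees of its components.

Call a sheaf \emph{admissible} if it is defined over a finite field, is
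mixed of integral weights $\leq0$, and has bounded complexity. Let $\mcA$
be an admissible sheaf on an open subset of $\Pp^1$. Where it is lisse,
it has a weight filtration, and the quotient of weight $0$ is
geometrically semisimple \cite[3.4.1]{WeilII}. We call the geometrically
irreducible summands of this quotient the \emph{constituents} of $\mcA$,
and we view them as representations of the Galois group of $\bFq(X)$.
Over a large enough finite field, each of them comes from an admissible
middle extension of weight $0$. Since $\Pp^1$ is simply connected,
\emph{a non-trivial constituent is ramified at some point}.

\begin{theorem}[Deligne \cite{WeilII}]\label{th-rh}
Let $\mcA_1$, $\mcA_2$ be admissible sheaves on $\Pp^1$ with trace
functions $t_1$, $t_2$. If they have no common constituent, then
$\sum_{x\in k}t_1(x)\ov{t_2(x)}\ll Q^{1/2}$. Otherwise this sum is not
$o(Q)$ as $k$ varies.
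\end{theorem}

\begin{lemma}\label{lm-constr}
Let $\mcA$ be an admissible sheaf on $\Aa^1\times\Aa^n$, with $n$ bounded,
and let $t$ be its trace function. Let $Z$ be the set of $p\in\bFq^n$
such that the restriction of $\mcA$ to $\Aa^1\times\{p\}$ has a trivial
constituent. Then $Z$ is constructible and its closure has bounded
degree. Moreover, $Z$ is not dense if
\[
 \sum_{p\in k^n}\Bigl|\sum_{x\in k}t(x,p)\Bigr|^2=o(Q^{n+2})
 \quad\text{as }Q\to\infty.
\]
\end{lemma}

\begin{proof}
Let $\pi$ be the projection to $\Aa^n$. By the coinvariant formula for
$H^2_c$, we have $p\in Z$ if and only if the weight $2$ occurs in the
stalk of $R^2\pi_!\mcA$ at $p$. The weights are constant on each connected
stratum on which this sheaf is lisse, so $Z$ is a union of such strata.

Suppose that $Z$ is dense. On a dense open set, the inner sum is then
$t'(p)+O(Q^{1/2})$, where $t'$ is the trace function of a non-zero lisse
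sheaf which is pure of weight $2$. The Riemann Hypothesis for its sheaf
of endomorphisms gives $\limsup Q^{-n-2}\sum_p|t'(p)|^2\geq1$.
\end{proof}

The next statement is \cite[Th.~2.4]{FKMS}, which is based on \cite{Xu}.

\begin{theorem}\label{th-xu}
Let $\Sigma$ be the trace function of a complex on $\Aa^n_{\Fq}$ which is
mixed of integral weights, with $n$ and the complexity bounded. Let $t$
and $A$ be positive integers such that
$\sum_{x\in k^n}|\Sigma(x)|^{2t}\ll Q^A$ for all $k$. Then for each
integer $w$, we have $\Sigma(x)\ll q^{(w-1)/2}$ for all $x\in\Fq^n$
outside a subvariety of bounded degree and of dimension $\leq A-tw$.
\end{theorem}

We count points in boxes of side at most $q$ by the Schwartz--Zippel
lemma. A subvariety of bounded degree and dimension $d$ has $O(V^d)$
points in a cube of side $V$. A hypersurface of bounded degree contains a
proportion $O(1/V)$ of any box whose sides are all at least $V$.

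Finally, for a matrix $A=(a(m,n))_{m\sim M,\,n\sim N}$ with bounded
entries, we have
\begin{equation}\label{eq-box}
 \|A\|^4\leq\Tr\bigl((AA^*)^2\bigr)\ll MN\max_{m',n'}
 \Bigl|\sum_{m,n}a(m,n)\ov{a(m,n')a(m',n)}\Bigr|.
\end{equation}

\section{Correlation sums along lines}\label{sec-lines}

In this section and the next two, $\mcF$ is not exceptional. For
$a\in\bFq$, put $\mcF_a=\mcF\otimes\mcL_{\psi(ax)}$. None of these
sheaves is Kummer.

\subsection{The correlation sheaf}

Let $\mcD$ be the set of $r\in\bFq^\times$ such that
$[\times r]^*\mcF\otimes\mcL_{\psi(\xi x)}$ is geometrically isomorphic
to $\mcF$ for some $\xi$. It contains $1$. The following lemma is
essentially contained in \cite[\S6]{FKM2}.

\begin{lemma}
The set $\mcD$ is finite, of bounded size.
\end{lemma}

\begin{proof}
The pairs $(r,\xi)$ as above form a subgroup of the affine group. By
Lemma~\ref{lm-constr} it is constructible, hence closed, and of bounded
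degree. So it is enough to show that $\mcD$ is finite. If it is not, the
subgroup contains a maximal torus $\{(r,a(r-1))\}$, and then $\mcF_a$ is
invariant under all dilations. Being irreducible, $\mcF_a$ descends
through $x\mapsto x^n$ for every $n$ prime to $q$. Its Euler
characteristic on $\Gm$ is thus divisible by all these $n$, so it is
zero. Hence $\mcF_a$ is lisse and tame on $\Gm$. It is therefore Kummer,
which is a contradiction.
\end{proof}

Define a function on $\Pp^2(k)$ by
\[
 C(m_1:m_2:\xi)=Q^{-1/2}\sum_{n\in k}K(m_1n)\ov{K(m_2n)}\psi(\xi n)
\]
if $m_1m_2\neq0$ and $m_1/m_2\notin\mcD$, and by $C=0$ elsewhere. At the
former points, the sheaf attached to the summand has $H^0_c=H^2_c=0$.
Hence $-C$ is the trace function of an admissible sheaf $\mcC$ on
$\Pp^2$, namely a normalized $R^1\pi_!$ extended by zero. In particular
$C\ll1$. For $(a,b)\in\bFq^2$, let $\mcC_{a,b}$ be the pullback of $\mcC$
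by $r\mapsto(r:1:ar-b)$.

\begin{proposition}\label{pr-rigid}
Any geometrically irreducible sheaf $\mcH$ is a constituent of
$\mcC_{a,b}$ for at most $O(1)$ pairs $(a,b)\in\bFq^2$, uniformly in
$\mcH$.
\end{proposition}

\subsection{Multiplicative convolution}

We recall the following facts from \cite[Ch.~2--6]{CE}. The perverse
sheaves on $\Gm$ over $\bFq$ which have no Kummer subobject or quotient
form a neutral Tannakian category under middle convolution $*$. The dual
is the Verdier dual pulled back by $x\mapsto1/x$, and the dimension is
the Euler characteristic. The irreducible objects are the punctual
sheaves $\delta_\tau$, with $\delta_1$ the unit, and the objects
$\mcH[1]$, where $\mcH$ is an irreducible middle extension which is not
Kummer. Middle convolution preserves semisimplicity and purity. It is a
quotient of the convolution $*_!$ with compact support, and all the
irreducible factors of the kernel are Kummer.

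Moreover, a non-punctual object of dimension $1$ is hypergeometric, of
some type $(s,t)\neq(0,0)$ \cite[Th.~8.5.3]{ESDE}. Its $n$-th convolution
power has type $(ns,nt)$, so it has generic rank $n\max(s,t)\geq n$
\cite[Th.~8.4.2]{ESDE}.

The objects $\sF_a=\mcF_a[1]$ are irreducible in this category.

\begin{lemma}\label{lm-conv}
The constituents of $\mcC_{a,b}$ are the sheaves $\mcH$ such that
$\mcH[1]$ is a non-punctual irreducible summand of $\sF_a*\sF_b^\vee$.
\end{lemma}

\begin{proof}
On a dense open set, $\mcC_{a,b}[1]$ is equal to $\sF_a*_!\sF_b^\vee$, up
to normalization. By the facts above, we only have to check that
$\mcC_{a,b}$ has no Kummer constituent. Put $K_a(x)=K(x)\psi(ax)$. For
any character $\chi$ of $k^\times$, we have
\[
 \sum_rC(r:1:ar-b)\chi(r)=Q^{-1/2}\sum_xK_a(x)\chi(x)\,
 \ov{\sum_yK_b(y)\chi(y)}+O(Q^{1/2})\ll Q^{1/2},
\]
and Theorem~\ref{th-rh} applies.
\end{proof}

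\begin{lemma}\label{lm-irred}
Let $\sP$ be an irreducible object. Then $\sP*\sF_a$ is irreducible for
all but finitely many $a\in\bFq$.
\end{lemma}

\begin{proof}
We have $\End(\sP*\sF_a)=\Hom(\sP*\sP^\vee,\sF_a*\sF_a^\vee)$. So it
suffices to show that an irreducible object other than $\delta_1$ occurs
in $\sF_a*\sF_a^\vee$ for only finitely many $a$.

If $\delta_\tau$ occurs, then $[\times\tau]^*\mcF_a\simeq\mcF_a$. Thus
$\mcL_{\psi(a(1-\tau)x)}$ is a constituent of
$[\times\tau]^*\mcF\otimes\mcF^\vee$. For $\tau\neq1$, this leaves
finitely many $a$.

Now let $\mcH$ be a constituent of some $\mcC_{a,a}$, with trace function
$h$. By Lemmas~\ref{lm-conv} and~\ref{lm-constr}, it is enough to prove
that
\[
 \sum_{a\in k}|S(a)|^2\ll Q^{5/2},\quad\text{where}\quad
 S(a)=\sum_{r\in k}C(r:1:a(r-1))\ov{h(r)}.
\]
Let $E$ be the matrix with entries $E(s,t)=K((s+1)t)\ov{K(st)}$ for
$s\in k$ and $t\in k^\times$. We open the sum $C$ and substitute
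$s=1/(r-1)$ and $t=(r-1)n$. This gives
\[
 S(a)=Q^{-1/2}\sum_t\psi(at)\sum_sE(s,t)h_1(s)
\]
for some bounded function $h_1$, so that $\sum_a|S(a)|^2\ll Q\|E\|^2$.
With $G_r(x)=K(rx)\ov{K(x)}$, we have
\[
 \|E\|^4\leq\sum_{r,t\in k^\times}\Bigl|\sum_sE(s,rt)\ov{E(s,t)}\Bigr|^2
 \leq\sum_{r\in k^\times}\sum_{t\in k}
 \Bigl|\sum_xG_r(x+t)\ov{G_r(x)}\Bigr|^2.
\]
For $r\notin\mcD$, Plancherel's formula shows that the sum over $t$ is
$Q\sum_\xi|C(r:1:\xi)|^4\ll Q^2$. For $r\in\mcD$ it is $O(Q^3)$. Hence
$\|E\|^4\ll Q^3$, as required.
\end{proof}

\subsection{Proof of Proposition~\ref{pr-rigid}}

Let $Z$ be the set of pairs in question. We may assume that it is not
empty, so that $\mcH$ has bounded complexity and $\sP=\mcH[1]$ is an
irreducible object. By Lemma~\ref{lm-constr}, applied to the family
$\mcC_{a,b}\otimes\mcH^\vee$, the set $Z$ is constructible and it
suffices to show that it is finite.

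By Lemma~\ref{lm-conv}, the condition $(a,b)\in Z$ means that $\sF_a$ is
a summand of $\sP*\sF_b$, or equivalently that $\sF_b$ is a summand of
$\sP^\vee*\sF_a$. Each isomorphism class contains finitely many $\sF_a$,
because $\sF_a\simeq\sF_{a'}$ forces $\mcL_{\psi((a-a')x)}$ to occur in
$\mcF\otimes\mcF^\vee$. Therefore both projections $Z\to\bFq$ have finite
fibers.

Suppose that $Z$ is infinite. Both projections then have cofinite image.
By Lemma~\ref{lm-irred}, there is a finite set $X$ such that, for
$b\notin X$, the objects $\sP*\sF_b$ and $\sP^\vee*\sF_b$ are irreducible
and we can choose $a(b)$ with $(a(b),b)\in Z$. The map $b\mapsto a(b)$ has
finite fibers. So for any $n\geq1$, there are $b_0,\ldots,b_n$ outside
$X$ with $b_{i+1}=a(b_i)$. We then have
\[
 \sF_{b_{i+1}}\simeq\sP*\sF_{b_i},\qquad
 \sF_{b_i}\simeq\sP^\vee*\sF_{b_{i+1}}.
\]
Comparing dimensions gives $\dim\sP=1$. Moreover
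$\sF_{b_n}\simeq\sP^{*n}*\sF_{b_0}$, so that $\sP^{*n}$ is a summand of
$\sF_{b_n}*\sF_{b_0}^\vee$. Thus $\mcC_{b_n,b_0}$ has a constituent of
rank at least $n$. This is impossible for large $n$, since the stalks of
$\mcC$ have bounded dimension. \qed

\section{Covering by lines and proof of Theorem~\ref{th-saving}}
\label{sec-cover}

\subsection{Reduction to correlation sums}

Fix a smooth function $W\geq0$ with compact support such that $W\geq1$ on
$[1,2]$. Put $H=q/N$ and
\[
 T(m_1,m_2)=\sum_{n\in\Zz}W\Bigl(\frac nN\Bigr)K(m_1n)\ov{K(m_2n)}.
\]
If $m_1/m_2\notin\mcD$, the Poisson formula gives
\begin{equation}\label{eq-poisson}
 T(m_1,m_2)=\frac N{q^{1/2}}\sum_{\xi\in\Zz}
 \widehat W\Bigl(\frac\xi H\Bigr)C(m_1:m_2:\xi),
\end{equation}
and therefore $T(m_1,m_2)\ll\min(N,q^{1/2})$.

\begin{proposition}\label{pr-T}
Let $1\leq M\leq N$ with $MN\leq q$. Let $\Sigma$ be the sum of
$|T(m_1,m_2)|^2$ over the coprime $m_1,m_2\sim M$ such that
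$m_1/m_2\notin\mcD$. Then
\[
 \Sigma\lessapprox M^{3/2}N^{1/4}q^{3/4}(q^{1/2}+N)^{1/2}.
\]
\end{proposition}

Let us deduce Theorem~\ref{th-saving}. By the Cauchy--Schwarz inequality,
\[
 |B(\alpha,\beta)|^2\leq\|\beta\|_2^2\sum_{m_1,m_2\sim M}
 |\alpha_{m_1}\alpha_{m_2}T(m_1,m_2)|.
\]
The pairs with ratio in $\mcD$ contribute $O(N\|\alpha\|_2^2)$ to the sum.
We sort the others by their greatest common divisor $g\leq M$. For each
$g$, we use Cauchy--Schwarz and apply the proposition to $M/g$ and to
$[\times g]^*\mcF$, which has bounded complexity and the same set $\mcD$.
Since $\sum_g\sum_m|\alpha_{gm}|^2\lessapprox\|\alpha\|_2^2$, we obtain
\[
 B(\alpha,\beta)\lessapprox\|\alpha\|_2\|\beta\|_2
 \bigl(N^{1/2}+M^{3/8}N^{1/16}q^{3/16}(q^{1/2}+N)^{1/8}\bigr).
\]
This is Theorem~\ref{th-saving}, and it implies Theorem~\ref{th-main}(2).

The rest of this section proves Proposition~\ref{pr-T}. If $M^2\leq H$,
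then
\[
 \Sigma\ll M^2\min(N^2,q)\leq M^{3/2}H^{1/4}N^{1/2}q^{3/4}
 =M^{3/2}N^{1/4}q,
\]
which suffices. We thus assume that $M^2>H$, and we put $R=M/H^{1/2}$ and
$D=H/R$. From $M\leq\min(N,H)$ we get
\begin{equation}\label{eq-sizes}
 1\leq R\leq H^{1/2}\leq D,\qquad H\leq q^{2/3},\qquad M\leq q^{1/2}.
\end{equation}
The reader may keep in mind the case $M=N=H=q^{1/2}$, $R=D=q^{1/4}$.

\subsection{The covering}

\begin{lemma}\label{lm-delta}
There are smooth functions $w_c$, for $1\leq c\leq3R$, such that
$w_c^{(i)}(y)\ll_{i,A}(1+|y|)^{-A}$ for all $i,A\geq0$, and
\[
 \sum_{c\leq3R}\sum_{n\in\Zz}w_c\bigl(R(c\vartheta-n)\bigr)=1
 \quad\text{for all }\vartheta\in\Rr.
\]
\end{lemma}

\begin{proof}
Let $\omega$ be smooth, even and supported on $R/2\leq|t|\leq3R$, with
$\sum_{c\geq1}\omega(c)=1$ and $\omega^{(i)}\ll_iR^{-1-i}$. Let $\omega_0$
be a fixed smooth even function, supported on $[-1,1]$, with
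$\omega_0(0)=1$. Put $h_c(t)=\omega_0(ct/R^2)(\omega(c)-\omega(t))$. This
vanishes unless $c,|t|\leq3R$, and $h_c^{(i)}\ll_iR^{-1-i}$.

As in \cite{DFI}, the sum of $h_c(n/c)$ over the positive divisors $c$ of
$n$ is $1$ if $n=0$, and is $0$ otherwise. Hence
$\sum_c\sum_{t\in\Zz}h_c(t)e(ct\vartheta)=1$. Poisson summation in $t$
gives the result, with $w_c(y)=\widehat h_c(y/R)$.
\end{proof}

Let $\Gamma\subset\Pp^2$ be a curve of bounded degree outside which $\mcC$
is lisse. Choose a bounded integer $j\geq1$ such that the line
$m_2+jm_1=0$ is not contained in $\Gamma$. From now on we use the
coordinates $(x_1:x_2:\xi)$ on $\Pp^2$, where $x_1=m_1$ and
$x_2=m_2+jm_1$. In the sum $\Sigma$, the integers $x_1$ and $x_2$ are
coprime, and $M\leq x_1\leq x_2\leq(2j+2)M$.

Lemma~\ref{lm-delta} with $\vartheta=\xi\ov x_1/x_2$ reads
\begin{equation}\label{eq-one}
 1=\sum_{c\leq3R}\ \sum_{\substack{a\in\Zz\\ ax_1\equiv c\xi\ (x_2)}}
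 w_c\Bigl(\frac{Ra}{x_2}\Bigr)
 =\sum_{du=x_2}\ \sum_{\substack{c\leq3R/d\\(c,u)=1}}\
 \sum_{\substack{a\in\Zz\\ ax_1\equiv c\xi\ (u)}}
 w_{dc}\Bigl(\frac{Ra}u\Bigr).
\end{equation}
In the second form we have taken out $d=(c,x_2)$, which must divide $a$.
Given $d$ and $c$, there are unique integers $y$ and $\rho$ such that
\[
 x_1=cy+\rho u,\qquad0\leq y<u.
\]
They satisfy $(y,u)=1$ and $|cy/u+\rho|\leq d$. The last congruence in
\eqref{eq-one} says that $\xi=ay+bu$ for some $b\in\Zz$. The point
$(x_1:x_2:\xi)$ is then the image of $z=y\ov u\in\Fq$ under the
parametrized line
\[
 \varphi_{\bc,\bp}\colon\Pp^1\to\Pp^2,\qquad z\mapsto(cz+\rho:d:az+b),
\]
where $\bc=(c,\rho)$ and $\bp=(a,b)$. Define
\begin{gather*}
 \gamma_{\bc,\bp}(u,t)=w_{dc}\Bigl(\frac{Ra}u\Bigr)
 \widehat W\Bigl(\frac{u(at+b)}H\Bigr),\\
 S(u,y;\bc)=\sum_{\bp\in\Zz^2}\gamma_{\bc,\bp}\Bigl(u,\frac yu\Bigr)
 C(\varphi_{\bc,\bp}(y\ov u)).
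\end{gather*}
Let $\cU$ be the set of coprime pairs $(u,y)$ with $M\leq du\leq(2j+2)M$
and $0\leq y<u$, so that $|\cU|\ll(M/d)^2$. We insert \eqref{eq-one} in
\eqref{eq-poisson} and apply Cauchy--Schwarz to the sums over $d\mid x_2$
and over $c$. This gives
\begin{equation}\label{eq-sigmad}
 \Sigma\lessapprox\frac{N^2}q\sum_{d\leq3R}\frac Rd\,\Sigma_d,\qquad
 \Sigma_d=\sum_{(u,y)\in\cU}\ \sum_{\substack{1\leq c\leq3R/d\\
 |cy/u+\rho|\leq d}}|S(u,y;\bc)|^2.
\end{equation}

We fix $d$. In order to make the ranges of $\bc$ and $\bp$ independent of
$(u,y)$, we localize the real number $y/u$. Let
\[
 A_1=\frac{3q^\eps M}{dR},\qquad A_2=\frac{4q^\eps dH}M,
\]
and for $\theta\in[0,1]$ put
\begin{align*}
 \cU_\theta&=\{(u,y)\in\cU: |y/u-\theta|\leq1/R\},\\
 \cR_\theta&=\{(c,\rho)\in\Zz^2: 1\leq c\leq3R/d,\ |c\theta+\rho|\leq4d\},\\
 \cP_\theta&=\{(a,b)\in\Zz^2: |a|\leq A_1,\ |a\theta+b|\leq A_2\}.
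\end{align*}
Since $d\leq3R$ and $M/R^2=H/M\geq1$, we have
$1\leq A_1,A_2\lessapprox H^{1/2}$. Hence $|\cR_\theta|\ll R$ and
$|\cP_\theta|\ll A_1A_2\lessapprox D$.

Let $(u,y)\in\cU_\theta$. Every $\bc$ which occurs in \eqref{eq-sigmad}
lies in $\cR_\theta$. If $\bp\notin\cP_\theta$, then either
$R|a|/u\gg q^\eps$, or $|ay/u+b|\geq A_2-A_1/R\geq q^\eps dH/M$. These
$\bp$ are thus negligible, by the rapid decay of $w_{dc}$ and
$\widehat W$. Each element of $\cU$ belongs to $\cU_\theta$ for a set of
$\theta$ of measure between $1/R$ and $2/R$. By positivity, we conclude
that
\begin{equation}\label{eq-local}
 \Sigma_d\leq R\int_0^1\sum_{(u,y)\in\cU_\theta}\
 \sum_{g\in\cR_\theta\times\cP_\theta^2}
 \gamma_g\Bigl(u,\frac yu\Bigr)G_g(y\ov u)\,d\theta+O(q^{-10}),
\end{equation}
where for $g=(\bc,\bp_1,\bp_2)$ we write
\[
 \gamma_g=\gamma_{\bc,\bp_1}\ov{\gamma_{\bc,\bp_2}},\qquad
 G_g(z)=C(\varphi_{\bc,\bp_1}(z))\ov{C(\varphi_{\bc,\bp_2}(z))}.
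\]

\subsection{Diagonal estimates}

Put $\mcA_{\bc,\bp}=\varphi_{\bc,\bp}^*\mcC$. We call $(\bc,\bp)$
\emph{proper} if the line $\varphi_{\bc,\bp}(\Pp^1)$ is not contained in
$\Gamma$. Its \emph{singular points} are then the $O(1)$ points of
$\varphi_{\bc,\bp}^{-1}(\Gamma)$. We call $g=(\bc,\bp_1,\bp_2)$
\emph{generic} if both pairs $(\bc,\bp_i)$ are proper and the two sheaves
$\mcA_{\bc,\bp_i}$ have no common constituent.

\begin{lemma}\label{lm-diag}
The number of $g\in\cR_\theta\times\cP_\theta^2$ which are not generic is
$\lessapprox RD$. Moreover,
\[
 \int_0^1\sum_{g,g'\text{ generic}}
 \Bigl|\sum_{z\in\Fq}G_g(z)\ov{G_{g'}(z)}\Bigr|\,d\theta
 \lessapprox R^2D^4(q^{1/2}+dN).
\]
\end{lemma}

\begin{proof}
Fix $\bc$. The elements $\bp$ of $\cP_\theta$ are distinct modulo $q$, so
they give distinct lines, and only $O(1)$ of these lie in $\Gamma$. The
sheaves $\mcA_{\bc,\bp}$ are the pullbacks, by one and the same
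automorphism of $\Pp^1$, of sheaves $\mcC_{a',b'}$ with distinct
$(a',b')$. By Proposition~\ref{pr-rigid},
\begin{equation}\label{eq-rigid}
 \text{given $\bc$ and a constituent of $\mcA_{\bc,\bp}$, there are
 $O(1)$ choices for $\bp$.}
\end{equation}
The first assertion follows.

\emph{Step 1: a common singular point.} Let $g=(\bc,\bp_1,\bp_2)$ and
$g'=(\bc',\bp_3,\bp_4)$ be generic. By Theorem~\ref{th-rh}, the sum over
$z$ is $O(q^{1/2})$ unless the four sheaves have constituents
$\mcH_1,\ldots,\mcH_4$ such that $\mcH_1\otimes\mcH_2^\vee$ and
$\mcH_3\otimes\mcH_4^\vee$ have a common irreducible summand. In that case
we call the pair $(g,g')$ \emph{diagonal}, and we bound the sum by $O(q)$.

The common summand is non-trivial because $g$ is generic, so it is
ramified at some point. This point is singular for one line of $g$ and
for one line of $g'$, say for $(\bc,\bp_1)$ and $(\bc',\bp_3)$. Once these
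two pairs and $\bp_2$ are chosen, there are $O(1)$ possibilities for
$\mcH_4$, since it is a summand of
$\mcH_1^\vee\otimes\mcH_2\otimes\mcH_3$. By \eqref{eq-rigid}, there are
then $O(1)$ possibilities for $\bp_4$. The number of diagonal pairs is
therefore
\begin{equation}\label{eq-nu}
 \lessapprox D\sum_{z\in\Pp^1(\bFq)}\nu(z)^2,
\end{equation}
where $\nu(z)$ counts the proper $(\bc,\bp)\in\cR_\theta\times\cP_\theta$
for which $z$ is singular. Note that $\sum_z\nu(z)\lessapprox RD$.

\emph{Step 2: a bound for $\nu(z)$.} View $\bc$ and $\bp$ as linear forms
on a fixed vector representing $z$. Let $\mu_1(z)$ and $\mu_2(z)$ be the
numbers of non-zero elements of $\cR_\theta-\cR_\theta$ and of
$\cP_\theta-\cP_\theta$ which vanish at $z$. A given value is taken at $z$
by at most $1+\mu_1(z)$ forms $\bc$, and by at most $1+\mu_2(z)$ forms
$\bp$.

Call $(x_1:x_2)$ special if $\Gamma$ contains $(x_1:x_2:\xi)$ for all
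$\xi$. There are $O(1)$ special points, and $(1:0)$ is not one of them, by
our choice of $j$. So the first two coordinates of $\varphi_{\bc,\bp}(z)$
give a special point for $O(1+\mu_1(z))$ values of $\bc$ if
$z\neq\infty$, and for none if $z=\infty$. For any other $\bc$, the
condition $\varphi_{\bc,\bp}(z)\in\Gamma$ leaves $O(1)$ values for $\bp$ at
$z$. Hence $\nu(z)\lessapprox D(1+\mu_1(z))+R(1+\mu_2(z))$. As $R\leq D$,
it follows that
\begin{equation}\label{eq-nu2}
 \nu(z)^2\lessapprox D\nu(z)+D^2\mu_1(z)^2+R^2\mu_2(z)^2.
\end{equation}

\emph{Step 3: averaging over $\theta$.} The sum $\sum_z\mu_2(z)^2$ counts
the pairs of non-zero vectors of $\cP_\theta-\cP_\theta$ whose determinant
is divisible by $q$. This determinant is $O(A_1A_2)$, which is less than
$q$ for small $\eps$ by \eqref{eq-sizes}, so it is zero. Up to order, the
two vectors are thus $s(a,b)$ and $s'(a,b)$, where $(a,b)$ is primitive,
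$1\leq|s'|\leq s$, $|a|\leq2A_1/s$ and $|a\theta+b|\leq2A_2/s$.

The case $a=0$ gives $O(A_2^2)$ pairs. For $a\neq0$, the number of
possible $b$ has mean value $4A_2/s$ over $\theta\in[0,1]$. Hence
\[
 \int_0^1\sum_z\mu_2(z)^2d\theta\ll A_2^2+\sum_{s\leq2A_1}\frac{A_1A_2}s
 \lessapprox\frac{d^2H}{R^2}+D.
\]
The same argument gives the bound $\lessapprox d^2+R$ for $\mu_1$. Using
\eqref{eq-nu2}, \eqref{eq-sizes} and $d\leq3R$, we get
\[
 \int_0^1\sum_z\nu(z)^2d\theta\lessapprox RD^2+D^2(d^2+R)+d^2H+R^2D
 \ll dRD^2.
\]
By \eqref{eq-nu}, the diagonal pairs contribute
$\lessapprox dRD^3q=R^2D^4dN$. The other pairs contribute
$\lessapprox R^2D^4q^{1/2}$.
\end{proof}

\subsection{Conclusion}

The non-generic $g$ contribute $\lessapprox(M/d)^2RD$ to \eqref{eq-local}.
For the others, put
\[
 \Phi_\theta(z;u,t)=\sum_{g\text{ generic}}\gamma_g(u,t)G_g(z),
\]
where $(u,t)$ lies in the rectangle $M\leq du\leq(2j+2)M$,
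$|t-\theta|\leq1/R$. Rescale this rectangle to the unit square. Since
$uA_1/(HR)\lessapprox1$, the derivatives of order at most $2$ of the
$\gamma_g$ are then $\lessapprox1$. The inequality
$\sup|f|^2\ll\sum_{i,i'\leq1}\iint|\partial_1^i\partial_2^{i'}f|^2$ on the
unit square gives
\[
 \sum_{z\in\Fq}\sup_{u,t}|\Phi_\theta(z;u,t)|^2\lessapprox
 \sum_{g,g'\text{ generic}}\Bigl|\sum_{z\in\Fq}G_g(z)\ov{G_{g'}(z)}\Bigr|.
\]

The map $(u,y)\mapsto y\ov u$ has fibers of bounded size on $\cU$. Indeed,
two distinct fractions $y/u$ and $y'/u'$ with the same image differ by at
least $q/(uu')\gg1$. By Cauchy--Schwarz and Lemma~\ref{lm-diag}, the
generic $g$ therefore contribute to \eqref{eq-local} at most
\[
 \Bigl(R\int_0^1|\cU_\theta|d\theta\Bigr)^{1/2}
 \Bigl(R\int_0^1\sum_{\cU_\theta}|\Phi_\theta|^2d\theta\Bigr)^{1/2}
 \lessapprox\frac MdR^{3/2}D^2(q^{1/2}+dN)^{1/2}.
\]
We sum over $d$ in \eqref{eq-sigmad} and use $NRD=q$, which gives
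\[
 \Sigma\lessapprox qM\Bigl(\frac MD+R^{1/2}(q^{1/2}+N)^{1/2}\Bigr).
\]
Here $M/D\leq R\leq R^{1/2}q^{1/4}$ and $R^{1/2}=M^{1/2}(N/q)^{1/4}$. This
proves Proposition~\ref{pr-T}. \qed

\section{Sheaves with arbitrary monodromy}\label{sec-mono}

We now prove Theorem~\ref{th-main}(1). We may assume that
$\delta\leq1/4$, and we put $t=\lceil1/\delta\rceil$ and $l=6t$.

\subsection{Reduction to complete sums}

For $P=(r,r',s)\in k^2\times k^\times$, put
$K_P(v,w)=K(s(r+v)(r'+w))$. For a tuple $\bP=(P_1,\ldots,P_{2t})$, with
$P_i=(r_i,r'_i,s_i)$, let $\bK_{\bP}$ be the matrix with entries
\[
 \bK_{\bP}(v,w)=\prod_{i=1}^tK_{P_i}(v,w)\ov{K_{P_{i+t}}(v,w)},
 \qquad v,w\in k.
\]
We consider the following condition.
\begin{quote}
(G) For every $k$, all but $O(Q^{3t})$ tuples $\bP$ have the property that
$\sum_v\bK_{\bP}(v,w)\ov{\bK_{\bP}(v,w')}\ll Q^{1/2}$ for all but $O(Q)$
pairs $(w,w')\in k^2$.
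\end{quote}

\begin{proposition}\label{pr-G}
If \textup{(G)} holds, then Theorem~\textup{\ref{th-main}(1)} holds for
$\mcF$.
\end{proposition}

\begin{proof}
For $\mathbf v,\mathbf w\in k^l$, with indices taken modulo $l$, let
\[
 \Sigma(\mathbf v,\mathbf w)=\sum_P\prod_{i=1}^l
 K_P(v_i,w_i)\ov{K_P(v_{i+1},w_i)}.
\]
This is the trace function of a complex of bounded complexity which is
mixed of integral weights. If $\bP$ has the property in (G), then
$\Tr((\bK_{\bP}\bK_{\bP}^*)^2)\ll Q^3$, and hence
$\Tr((\bK_{\bP}\bK_{\bP}^*)^l)\ll Q^{3l/2}$. Exchanging the order of
summation, as in \cite[\S8]{FKMS}, we get
\[
 \sum_{\mathbf v,\mathbf w}|\Sigma(\mathbf v,\mathbf w)|^{2t}
 =\sum_{\bP}\Tr\bigl((\bK_{\bP}\bK_{\bP}^*)^l\bigr)
 \ll Q^{6t+3l/2}+Q^{3t+2l}\ll Q^{3t+2l}.
\]
By Theorem~\ref{th-xu}, for $i=1,2,3$ we have $\Sigma\ll q^{1+i/2}$ over
$\Fq$ outside a subvariety of bounded degree and of codimension at least
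$it$. Let $V=\lceil q^{1/(2t)}\rceil$ and
$A_P=(K_P(v,w))_{1\leq v,w\leq V}$. The Schwartz--Zippel lemma gives
\begin{equation}\label{eq-AP}
 \sum_P\|A_P\|^{2l}\leq\sum_P\Tr\bigl((A_PA_P^*)^l\bigr)
 \ll V^{2l}\sum_{i=0}^3q^{(3+i)/2}V^{-it}\ll V^{2l}q^{3/2}.
\end{equation}

Put $U=\lfloor M/V\rfloor$ and $U'=\lfloor N/V\rfloor$, and extend $\alpha$
and $\beta$ by zero. Then
\[
 UU'V^2B(\alpha,\beta)=\sum_{x,y,u,u'}\ \sum_{1\leq v,w\leq V}
 \alpha_{x+uv}\beta_{y+u'w}K_P(v,w),\qquad P=(x\ov u,y\ov{u'},uu'),
\]
where $0\leq x<2M$, $0\leq y<2N$, $1\leq u\leq U$ and $1\leq u'\leq U'$.
There are $\asymp(MN/V)^2$ such quadruples. By the divisor bound, each $P$
arises $\lessapprox1+MN/q$ times. We bound the inner sum using $\|A_P\|$,
and then apply Cauchy--Schwarz, H\"older's inequality and \eqref{eq-AP}.
This gives
\[
 \frac{|B(\alpha,\beta)|^2}{\|\alpha\|_2^2\|\beta\|_2^2}
 \leq\frac1{UU'V^2}\sum_{x,y,u,u'}\|A_P\|^2
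 \lessapprox MN\Bigl(\frac{q^{3/2}V^2(1+MN/q)}{(MN)^2}\Bigr)^{1/l}
 \ll MNq^{-\delta/l},
\]
since $V^2\ll q^\delta$ and $MN\geq q^{3/4+\delta}$.
\end{proof}

\subsection{Sheaves ramified on $\Gm$}

Suppose that the set $S\subset\bFq^\times$ of points where $\mcF$ is
ramified is not empty, and fix $\sigma\in S$. We check (G). Call two
indices $i\neq j$ linked if $(r_i,r'_i)=(r_j,r'_j)$ and $s_i/s_j$ is a
quotient of two elements of $S$. Only $O(Q^{3t})$ tuples have every index
linked to another one. So we may assume that some index, say $1$, is
linked to no other.

Let $w$ and $w'$ be different from all the $-r'_i$. The sheaf attached to
$v\mapsto K_{P_1}(v,w)$ is irreducible, and is ramified at
\[
 v_0=\frac\sigma{s_1(r'_1+w)}-r_1.
\]
For $i\neq1$, consider $s_i(r_i+v_0)(r'_i+w)$ as a rational function of
$w$. It is constant only if $(r_i,r'_i)=(r_1,r'_1)$, and its value
$s_i\sigma/s_1$ then lies outside $S\cup\{0\}$. So for all but $O(1)$
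values of $w$, the factors $K_{P_i}(\cdot,w)$ with $i\neq1$ are lisse at
$v_0$, and $r_i+v_0\neq0$ for all $i$. For each such $w$, all the factors
$K_{P_i}(\cdot,w')$ are lisse at $v_0$, except for $O(1)$ values of $w'$.

An irreducible sheaf ramified at $v_0$ is not a constituent of a sheaf
which is lisse at $v_0$. Hence (G) follows from Theorem~\ref{th-rh}.

\subsection{Sheaves lisse on $\Gm$}

If the geometric monodromy group is infinite, Theorem~\ref{th-main}(1) is
\cite[Th.~1.1]{FKMS}. So assume that $\mcF$ is lisse on $\Gm$ and has
finite monodromy.

By Jordan's theorem, the monodromy group has an abelian normal subgroup of
bounded index $d$. As $d<q$, the corresponding covering of $\Gm$ is
$x=y^d$. The pullback of $\mcF$ is a sum of rank one sheaves, which are
conjugate under the $d$-th roots of unity $\zeta$. Their Swan conductors
are bounded, hence less than $q$. They are therefore tame twists of sheaves
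$\mcL_{\psi(f(\zeta y))}$, for a single Laurent polynomial
$f=\sum_{\kappa\neq0}a_\kappa y^\kappa$ over $\bFq$ with bounded exponents.

If $f$ is a polynomial in $x=y^d$, then $\mcF\otimes\mcL_{\psi(-f)}$ is
tame and irreducible, hence Kummer, and we may take $d=1$. As $\mcF$ is not
exceptional, we are in one of the following cases:
\begin{enumerate}
\item[(a)] $a_\kappa\neq0$ for some $\kappa$ with $\kappa<0$ or
$d\nmid\kappa$;
\item[(b)] $d=1$, and $f$ is a polynomial of degree $\kappa\geq2t$;
\item[(c)] $d=1$, and $f$ is a polynomial of degree $\kappa$ with
$2\leq\kappa<2t$.
\end{enumerate}

\begin{lemma}
In cases \textup{(a)} and \textup{(b)}, condition \textup{(G)} holds.
\end{lemma}

\begin{proof}
Given $\bP$, let $L$ be the extension of $\bFq(v)$ generated by $d$-th
roots $y_i$ of the $v+r_i$, with $y_i=y_j$ when $r_i=r_j$. Define $L'$ and
$y'_i$ in the same way from the $w+r'_i$. For each choice
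$\sigma=(\sigma_i)$ of $d$-th roots of the $s_i$, put
\[
 \Phi_\sigma=\sum_{i=1}^{2t}\pm f(\sigma_i\,y_i\otimes y'_i)
 \in L\otimes_{\bFq}L',
\]
where the sign is $+$ for $i\leq t$ and $-$ otherwise. Call $\bP$
\emph{bad} if some $\Phi_\sigma$ has image zero in
$(L/\bFq)\otimes(L'/\bFq)$.

Suppose that $\bP$ is not bad, and let $w,w'$ be different from all the
$-r'_i$. Choose places $\tilde w$ and $\tilde w'$ of $L'$ above them. Over
$L$, the sheaf attached to $\bK_{\bP}(\cdot,w)$ is a sum of tame twists of
the Artin--Schreier sheaves of functions $\Phi_\sigma(\cdot,\tilde w)$.
These functions have poles of order less than $q$. So the sum in (G) is
$O(Q^{1/2})$ unless some difference
$\Phi_\sigma(\cdot,\tilde w)-\Phi_{\sigma'}(\cdot,\tilde w')$ is constant.
There is a linear form $\lambda$ on $L/\bFq$ such that
$(\lambda\otimes1)\Phi_\sigma\in L'$ is not constant. This function has
bounded degree, and its value at $\tilde w$ would be determined by
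$\sigma'$ and $\tilde w'$. For each $w'$, this excludes $O(1)$ values of
$w$, as required.

It remains to count the bad tuples. We claim that, for a suitable $\sigma$
and for every $j$, they satisfy
\begin{equation}\label{eq-bad}
 \sum_{i:\,r_i=r_j}\pm\sigma_i^\kappa=0,\qquad
 \sum_{i:\,r'_i=r'_j}\pm\sigma_i^\kappa=0.
\end{equation}
In case (a), consider the powers $y^n$ of the distinct elements $y$ among
the $y_i$, with $n<0$ or $d\nmid n$. By Kummer theory and partial
fractions, they are linearly independent modulo $\bFq[v]$. The same holds
in $L'$. So the coefficient of each $y_j^\kappa\otimes(y'_j)^\kappa$ in
$\Phi_\sigma$ vanishes, and \eqref{eq-bad} follows by summing these
coefficients.

In case (b), the coefficient $a_\kappa\sum_i\pm s_i^\kappa(v+r_i)^\kappa$
of $w^\kappa$ in $\Phi_\sigma$ is constant. The polynomials
$(v+r)^{\kappa-1}$, for at most $\kappa$ distinct values of $r$, are
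linearly independent. Differentiating in $v$ thus gives the first
equation, and the second follows by symmetry.

By \eqref{eq-bad}, each $r'_j$ is repeated, so there are $O(Q^t)$ choices
for the $r'_j$. If the $r_j$ take $n$ distinct values, there are $O(Q^n)$
choices for them, and \eqref{eq-bad} leaves $O(Q^{2t-n})$ choices for the
$s_j$. The total is $O(Q^{3t})$.
\end{proof}

\subsection{Polynomial phases of small degree}

In case (c), the pair $(\chi,f)$ such that
$\mcF\simeq\mcL_\chi\otimes\mcL_{\psi(f)}$ is unique, so it is defined over
$\Fq$. Thus $K(x)$ is proportional to $\chi(x)\psi(f(x))$, and we absorb
$\chi$ in the coefficients. By \eqref{eq-box}, it suffices to bound
\[
 S=\frac1{MN}\sum_{m\sim M}\sum_{n\sim N}
 \psi\bigl(f(mn)-f(mn')-f(m'n)\bigr).
\]
We apply Weyl differencing $\kappa$ times in $m$ and then, after H\"older's
inequality, $\kappa$ times in $n$. This gives
\[
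 |S|^{4^\kappa}\ll(MN)^{-\kappa}\sum_{|h_i|\leq M}\ \sum_{|h'_i|\leq N}
 \gamma(\mathbf h')\,\psi\bigl((\kappa!)^2a_\kappa\,
 h_1\cdots h_\kappa h'_1\cdots h'_\kappa\bigr)
\]
with bounded weights $\gamma$. The terms in which some variable is zero
contribute $O(1/M+1/N)$.

In the other terms, we fix $h_i$ and $h'_i$ for $i\geq3$, and group the
remaining variables according to $h_1h_2$ and $h'_1h'_2$ modulo $q$. The
matrix $(\psi(axy))_{x,y\in\Fq}$ has norm $q^{1/2}$ for $a\neq0$. The
congruence $n_1n_2\equiv n_3n_4$ modulo $q$ has $\lessapprox M^2+M^4/q$
solutions with $1\leq|n_i|\leq M$. Therefore
\[
 |S|^{4^\kappa}\lessapprox\frac1M+\frac1N+q^{1/2}
 \Bigl(\frac1{M^2}+\frac1q\Bigr)^{1/2}\Bigl(\frac1{N^2}+\frac1q\Bigr)^{1/2}
 \ll q^{-\delta}.
\]
Since $\kappa<2t$, the saving depends only on $\delta$. This completes the
proof of Theorem~\ref{th-main}. \qed

\section{Bounds for quotient kernels}\label{sec-quot}

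We finally prove Theorem~\ref{th-quotient}. The integer matrices used below
play a role similar to that of the Hecke amplifier in \cite{FKM1}.

After pulling back $\mcF$ by $x\mapsto1/x$ if necessary, we may assume that
$M\leq N$. We also assume that $\delta\leq1/4$, and we put $K(x/y)=0$ when
$xy=0$. By \eqref{eq-box}, it is enough to prove that
\[
 B'=\sum_{m\sim M}\sum_{n\sim N}\alpha_m\beta_nK(m/n)\ll MNq^{-\eta}
\]
when $|\alpha_m|,|\beta_n|\leq1$. We extend $\alpha$ and $\beta$ by zero,
and we put
\[
 l=\lceil1/\delta\rceil,\qquad\eta_0=\frac\delta{12l},\qquad L=q^{\delta/2},
 \qquad Y=q^{\eta_0/8},\qquad P=\frac{L^2N}M.
\]

\subsection{Covering by lattices}

For a prime $p\sim P$, the indicator functions of the $p+1$ sublattices of
index $p$ in $\Zz^2$ add up to $1+p\mathbf 1_{p\Zz^2}$. We insert this
identity in $B'$. The term $p\mathbf 1_{p\Zz^2}$ contributes $O(MN/P)$.
Since $p\leq N$, each lattice contains $O(MN/P)$ points with $m\sim M$ and
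$n\sim N$.

For the norm $\max(|x|/M,|y|/N)$, the successive minima of such a lattice
satisfy $\lambda_1\lambda_2\asymp(L/M)^2$. There are $O(P/Y^2)$ non-zero
integer vectors of norm less than $L/(YM)$. Each of them lies in exactly
one lattice of index $p$. So the lattices with $\lambda_1<L/(YM)$ contribute
$O(MN/Y^2)$.

Each of the other lattices has $\lambda_2\ll YL/M$. We choose a reduced
basis, and write the points of the lattice as $(gz,hz)$, where $z\in\Zz^2$
and $g$, $h$ are integral linear forms. Then $g$ and $h$ lie in the sets
$\cG_1$ and $\cG_2$ of forms whose coefficients are at most
$L_1\asymp YL$ and $L_2\asymp YLN/M$ in absolute value. The points which
occur in $B'$ have $z\neq0$ and $|z_1|,|z_2|\leq Z\asymp YM/L$. All three
bounds are less than $q/2$. Averaging over $p$, we obtain
\begin{equation}\label{eq-hecke}
 B'\ll\frac{MN}{Y^2}+\frac{\log P}P\sum_z\Bigl|\sum_{g\in\cG_1}
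 \sum_{h\in\cG_2}\vartheta(g,h)\alpha_{gz}\beta_{hz}
 K\Bigl(\frac{gz}{hz}\Bigr)\Bigr|,
\end{equation}
where $\vartheta(g,h)\in\{0,1\}$ does not depend on $z$.

For $\bg=(g,g',h,h')$, put
\[
 F_{\bg}(z)=K\Bigl(\frac{gz}{hz}\Bigr)
 \ov{K\Bigl(\frac{gz}{h'z}\Bigr)K\Bigl(\frac{g'z}{hz}\Bigr)}
 K\Bigl(\frac{g'z}{h'z}\Bigr).
\]
This depends only on the image of $z$ in $\Pp^1(\Fq)$. Two applications of
Cauchy--Schwarz bound the inner sum in \eqref{eq-hecke} by
$|\cG_1||\cG_2||\Phi(z)|^{1/4}$. Here $\Phi$ is the average over
$\bg\in\cG_1^2\times\cG_2^2$ of $\Theta(\bg)F_{\bg}$, for certain
$\Theta(\bg)\in\{0,1\}$.

\subsection{A moment estimate}

The function $F_{\bg}$ is the trace function of an admissible sheaf
$\mcA_{\bg}$ on $\Pp^1$, and these sheaves form a family over $\Aa^8$. At
two distinct points of $\Pp^1(k)$, the values of a linear form are
independent and uniformly distributed. Since $\mcF$ is not Kummer, we have
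\[
 \sum_{x,x'\in k}\Bigl|\sum_{y\in k}K(x/y)\ov{K(x'/y)}\Bigr|^2
 =\sum_\chi\Bigl|\sum_xK(x)\chi(x)\Bigr|^4\ll Q^3,
\]
where $\chi$ runs over the characters of $k^\times$. Opening the square, we
deduce that
\[
 \sum_{\bg\in k^8}\Bigl|\sum_{z\in\Aa^1(k)}F_{\bg}(z)\Bigr|^2
 \ll Q^2\cdot Q^6+Q\cdot Q^8=o(Q^{10}).
\]
By Lemma~\ref{lm-constr}, there is a hypersurface of bounded degree outside
which $\mcA_{\bg}$ has no trivial constituent. We enlarge it so that,
outside it, the four maps such as $z\mapsto gz/hz$ are automorphisms of
$\Pp^1$. Let $\Phi_0$ be the contribution to $\Phi$ of the $\bg$ outside
this hypersurface. Then $\Phi=\Phi_0+O(1/L)$.

For these $\bg$, call $z$ singular if one of the four maps sends it to $0$,
to $\infty$, or to a point where $\mcF$ is ramified. Each $\bg$ has $O(1)$
singular points. A given point of $\Pp^1(\bFq)$ is singular only for $\bg$
in a union of $O(1)$ hyperplanes, hence for a proportion $O(1/L)$ of all
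$\bg$.

We expand $\sum_z|\Phi_0(z)|^{2l}$ as an average over
$\bg_1,\ldots,\bg_{2l}$. Suppose that some $\bg_i$ shares no singular point
with the others. Every constituent of $\mcA_{\bg_i}$ is then ramified at a
point where all the other sheaves are lisse, so the sum over $z$ is
$O(q^{1/2})$. Otherwise, the graph which joins the indices sharing a
singular point has no isolated vertex, so it contains a forest with $l$
edges. Choosing the $\bg_i$ in turn from the roots, we see that such tuples
have proportion $O(L^{-l})$. Hence
\begin{equation}\label{eq-moment}
 \sum_{z\in\Pp^1(\Fq)}|\Phi_0(z)|^{2l}\ll q^{1/2}+qL^{-l}\ll q^{1/2}.
\end{equation}

\subsection{Conclusion}

By the divisor bound, there are $\lessapprox Z^2+Z^4/q$ pairs of vectors $z$
in \eqref{eq-hecke} which have the same image in $\Pp^1(\Fq)$. Summing over
these integer vectors, Cauchy--Schwarz and \eqref{eq-moment} give
\[
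 \frac1{Z^2}\sum_z|\Phi_0(z)|^l\lessapprox\frac{q^{1/4}}Z+q^{-1/4}
 \ll q^{-\delta/2}.
\]
This is where the exponent $1/4$ comes from. By H\"older's inequality, we
get $\sum_z|\Phi(z)|^{1/4}\ll Z^2q^{-\eta_0}$. Finally,
$|\cG_1||\cG_2|Z^2\ll Y^6PMN$, so \eqref{eq-hecke} gives
\[
 B'\ll MN\bigl(Y^{-2}+Y^6q^{-\eta_0}\log q\bigr)\ll MNq^{-\eta_0/5}.
\]
This proves Theorem~\ref{th-quotient}. \qed

\end{document}
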